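\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ul}{{\rm ul}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Ancient solutions with periodic directions]
{Liouville theorems for ancient solutions to 3-D Navier-Stokes system with periodic directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded ancient mild solution of the three dimensional Navier-Stokes system is constant if it is periodic in two directions, or helical, or axisymmetric and periodic along the axis. No smallness, decay or bound on the swirl is assumed. This settles the Liouville conjecture of Koch, Nadirashvili, Seregin and \v Sver\'ak in these three classes. If the velocity is allowed to grow linearly with a small slope, the only additional solutions are Couette flows and rigid rotations. The same estimate shows that local energy solutions in $\R\times\T^2$, with arbitrarily large non-decaying data, become smooth and relax to shear flows.
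\end{abstract}

\maketitle

\section{Introduction}

This paper is about solutions of the incompressible Navier-Stokes system
\begin{equation}\label{NS}
\begin{cases}
\p_tu+u\cdot\na u-\Delta u=-\na p,\\
\dive u=0,
\end{cases}
\end{equation}
which are periodic in one or two of the three space variables. Here $u$ is the velocity and $p$ the pressure. Our aim is to show that the dissipation in the periodic directions governs the large time behavior of such solutions, however large they are.

A solution defined on $]-\infty,0[\times\R^3$ is called ancient. It is called mild if it satisfies the Duhamel formulation of \eqref{NS}. Bounded ancient mild solutions are smooth, and they appear when one rescales a solution near a singularity. Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS} proposed the following problem, now known as the Liouville conjecture:
\begin{center}
{\sl is every bounded ancient mild solution of \eqref{NS} constant?}
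\end{center}

Let us review what is known. In \cite{KNSS} the conjecture is proved in two dimensions, and for axisymmetric flows without swirl. For axisymmetric flows with swirl it is proved there under the condition $|u|\leq C/r$, where $r$ is the distance to the axis; see also \cite{CSTY}. Later results of Lei and Zhang \cite{LZ} and of Lei, Zhang and Zhao \cite{LZZ} allow slower decay. They rest on the maximum principle for $\Gamma=ru^\theta$, and they require at least that $\Gamma$ be bounded. We refer to \cite{Zhang} for a survey. For periodic flows, the best result known to us is due to Lei, Ren and Zhang.

\begin{thm}[\cite{LRZ}]\label{thmLRZ}
{\sl Let $u$ be a bounded ancient mild solution of \eqref{NS} which is axisymmetric and periodic in $x_3$. If $ru^\theta$ is bounded, then $u$ is constant.}
\end{thm}

More is known for steady flows. Carrillo, Pan, Zhang and Zhao \cite{CPZZ} treated axisymmetric periodic solutions which vanish at infinity and have finite Dirichlet integral. Bang, Gui, Wang and Xie \cite{BGWX} proved, among other results, that bounded steady axisymmetric periodic solutions are constant, with no condition on $\Gamma$. Han, Wang and Xie \cite{HWX} did the same for bounded steady helical flows. These proofs use Saint-Venant type inequalities for the Dirichlet integral. For a time-dependent flow such inequalities contain one more term, the kinetic energy at an earlier time, and it does not tend to zero.

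Our approach comes from the work of Paicu and Zhang \cite{PZ} on the Navier-Stokes system with a large vertical viscosity. They subtract from the solution a free heat flow and a two dimensional flow, and they use the strong vertical dissipation to control what is left. In a layer, they turn vertical dissipation into damping by means of the Poincar\'e inequality. There is no large coefficient in our problem. But a periodic direction, seen from a distance $R$, is a direction of strong dissipation: it damps at a rate of order one, whereas a heat flow of size $M$ has strain $M/R$. We shall see that the ratio $M/R$ can play the role of the inverse vertical viscosity in \cite{PZ}.

Our main result is the following.

\begin{thm}\label{thm1}
{\sl Let $(u,p)$ be a smooth solution of \eqref{NS} on $]-\infty,0[\times\R^3$ with $u$ bounded. Assume that one of the following conditions holds:
\begin{itemize}
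\item[(a)] $u$ is periodic in two linearly independent directions;
\item[(b)] $u$ is periodic in $x_3$, and its average over a period is axisymmetric.
\end{itemize}
Then $u$ depends only on $t$. If $u$ is mild, it is constant.}
\end{thm}

We shall deduce it from a classification of solutions that may be unbounded. Let $d\in\{1,2\}$, and write $x=(y,z)$ with $y\in\R^d$ and $z\in\R^{3-d}$. Let $\Lambda$ be a lattice of full rank in $\R^{3-d}$, and put
$$\T=\R^{3-d}/\Lambda,\qquad \Omega=\R^d\times\T.$$
We give $\T$ total measure one, and we denote by $\bar f(y)$ the average of $f(y,\cdot)$ over $\T$. Let $\cV$ be the class of locally integrable vector fields of the form
\begin{equation}\label{defV}
\begin{aligned}
&\varphi=\varphi_2(y)e_2+\varphi_3(y)e_3&&\text{if } d=1,\\
&\varphi=\varphi^\theta(r)e_\theta+\varphi_3(r)e_3,\quad r=|y|,&&\text{if } d=2.
\end{aligned}
\end{equation}
For a solenoidal field $u$, the condition $\bar u\in\cV$ means that the flux $\bar u_1$ vanishes if $d=1$, and that $\bar u$ is axisymmetric if $d=2$.

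\begin{thm}\label{thm2}
{\sl There is $\delta_0>0$, depending only on $\Lambda$, with the following property. Let $(u,p)$ be a smooth solution of \eqref{NS} on $]-\infty,0[\times\Omega$ such that $\bar u(t)\in\cV$ for all $t$, and such that for some $A\geq0$
\begin{equation}\label{growth}
|u(t,y,z)|\leq A+\delta_0\bigl(|y|+|t|^{\frac12}\bigr).
\end{equation}
Then there are constants $\alpha,\beta$ such that
$$u=y\,\alpha+\beta\ \ (\alpha,\beta\in\{0\}\times\R^2)\ \text{ if } d=1,\qquad u=\alpha\,re_\theta+\beta e_3\ \ (\alpha,\beta\in\R)\ \text{ if } d=2.$$}
\end{thm}

\begin{rmk}
\begin{itemize}
\item[(1)] Case (b) removes the assumption on $ru^\theta$ from Theorem \ref{thmLRZ}. It also covers helical flows, that is, flows with $u(t,\mathcal O_sx+\kappa se_3)=\mathcal O_su(t,x)$ for all $s\in\R$. Here $\kappa\neq0$ and $\mathcal O_s$ is the rotation of angle $s$ about the $x_3$ axis. Indeed such a flow has period $2\pi|\kappa|$, and its average is axisymmetric. So the steady theorems quoted above from \cite{BGWX,HWX} extend to ancient solutions.

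\item[(2)] In case (a) the solution has no continuous symmetry, and no maximum principle is available. We know of no earlier result on the conjecture in this class for large solutions.

\item[(3)] By Theorem \ref{thm2}, solutions of sublinear growth are constant. This is sharp, because of Couette flows and rigid rotations. We do not know whether $\delta_0$ has to be small.

\item[(4)] The theorems do not cover flows with a single period and an arbitrary average. The average then interacts with itself, and our proof uses that it does not. That case remains open here, as does the full conjecture.
\end{itemize}
\end{rmk}

The estimate behind these theorems is local, and it holds for weak solutions. It therefore applies to the Cauchy problem. Leray \cite{Leray} proved that weak solutions of finite energy are eventually smooth. For data of infinite energy, results of this kind are known under a decay condition on the averages of $|u_0|^2$ over large balls \cite{BT}. For bounded data without decay in the two dimensional cylinder, Gallay and Slijep\v cevi\'c \cite{GS1,GS2} proved that the velocity stays bounded and that the flow becomes laminar. Their proof uses the maximum principle for the vorticity. We obtain the three dimensional version of their result.

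\begin{thm}\label{thm3}
{\sl Let $d=1$, and let $u$ be a local energy solution of \eqref{NS} on $]0,\infty[\times\Omega$ in the sense of Definition \ref{defLE}. Assume that its initial value satisfies $\|u_0\|_{\ul}\leq M_0$ with $M_0\geq1$. Then $u$ is smooth for $t\geq CM_0^{14}$, and for these times
$$\|u(t)\|_{L^\infty}+t^{\frac12}\|\na u(t)\|_{L^\infty}\leq CM_0,\qquad \|u(t)-\bar u(t)\|_{L^\infty}\leq Ce^{-ct/M_0^2}.$$
The constants $C,c>0$ depend only on $\Lambda$.}
\end{thm}

The rate $t^{-\frac12}$ is attained by a spreading shear layer. We have not tried to optimize the exponent $14$.

\smallskip

We end this section with some notation. Unless we say otherwise, the positive constants $C$ and $c$ depend only on $\Lambda$, and $a\lesssim b$ means $a\leq Cb$. For $k\in\Z^d$ we set
$$\mathcal C_k=\bigl(k+[0,1[^d\bigr)\times\T\quad\text{and}\quad\|f\|_{\ul}=\sup_{k}\|f\|_{L^2(\mathcal C_k)}.$$
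Functions of $y$ are regarded as functions on $\Omega$. Once a time $t_0$ is fixed, we write
$$B_R=\{|y|<R\}\times\T\quad\text{and}\quad Q_R=\,]t_0-R^2,t_0[\,\times B_R.$$
A scalar function of $(t,y)$ is called \emph{symmetric} if $d=1$, or if $d=2$ and it is radial in $y$.

\section{Ideas of the proof and structure of the paper}

As in the theory of thin domains \cite{RS}, we always write
\begin{equation}\label{split}
u=V+w,\qquad V=\bar u,\qquad q=p-\bar p.
\end{equation}
The oscillating part $w$ is damped, thanks to the Poincar\'e inequality on $\T$. But it can draw energy from $V$, and $\na V$ is not small. So we split once more on each cylinder $Q_{2R}$:
$$u=h+g+w.$$
Here $h$ is a free heat flow, and $g=V-h$ is the part of the average that has been produced by $w$ inside the cylinder. If $|u|\leq M$, we can arrange that $|h|\lesssim M$ and $|\na h|\lesssim M/R$.

In the energy balance for $g+w$, the exchange between $g$ and $w$ cancels exactly. The exchange between $h$ and $w$ is at most $\frac MR\int|w|^2$. So is the nonlinear energy flux through the lateral boundary, because $V$ is tangent to that boundary. This structure of the flux was already used in \cite{GS1,BGWX}. Only one term is left, namely $R^{-2}\int|g|^2$, and $g$ is not damped.

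The main point is that this term obeys the same bound:
\begin{equation}\label{idea}
R^{-2}\int_{Q_{2R}}|g|^2\lesssim\frac MR\int_{Q_{4R}}|w|^2.
\end{equation}
To see why, consider the simplest case of a steady flow with $d=1$. Then $V''=\sigma'$, where $\sigma=\overline{w_1(0,w_2,w_3)}$. Take for $h$ the affine function which agrees with $V$ at $y=\pm2R$. Then $g'$ is $\sigma$ minus its mean value on $]-2R,2R[$, and $g(\pm2R)=0$. Hence
$$\|g\|_{L^1(B_{2R})}\lesssim R\int_{B_{2R}}|w|^2\quad\text{and}\quad\|g\|_{L^\infty(B_{2R})}\leq2M.$$
The product of these two bounds is \eqref{idea}. In other words, $g$ is quadratic in $w$ when measured in $L^1$, while it is bounded independently of $w$ in $L^\infty$. For time-dependent flows we shall obtain the same information by duality.

It follows that the dissipation of $w$ in $Q_R$ is at most $CM/R$ times its dissipation in a larger region. For large $R$, this is incompatible with polynomial growth unless $w=0$.

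\smallskip

The paper is organized as follows.

Section \ref{S3} collects the basic properties of the splitting \eqref{split}.

Section \ref{S4} contains the construction of $h$, the estimate of $g$, and the resulting inequality for $w$.

Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{S5}, and Theorem \ref{thm3} in Section \ref{S6}.

Two technical lemmas of Section \ref{S3} are proved in the Appendix.

\section{Basics on the splitting}\label{S3}

We work with the suitable weak solutions of \cite{CKN}.

\begin{defi}\label{defadm}
{\sl Let $I$ be an open interval. A distributional solution $(u,p)$ of \eqref{NS} on $I\times\Omega$ is suitable if $u\in L^\infty_{\rm loc}(L^2_{\rm loc})\cap L^2_{\rm loc}(H^1_{\rm loc})$, $p\in L^{3/2}_{\rm loc}$, and for every nonnegative $\chi\in C_c^\infty(I\times\Omega)$ and almost every $t$,
\begin{equation}\label{LEI}
\int\chi|u|^2(t)+2\int^t\!\!\!\int\chi|\na u|^2\leq\int^t\!\!\!\int|u|^2(\p_t\chi+\Delta\chi)+(|u|^2+2p)\,u\cdot\na\chi.
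\end{equation}
We call it admissible if, in addition, $\bar u(t)\in\cV$ for almost every $t$, and $\int_J\|u\|_{L^3(\mathcal C_k)}^2dt$ grows at most polynomially in $k$ for each compact interval $J\subset I$.}
\end{defi}

\begin{lem}\label{lemV}
{\sl Let $a,b,\varphi\in\cV$ with $\varphi$ smooth, and let $\chi$ be smooth and symmetric. Then
$$\dive a=0,\qquad a\cdot\na\chi=0,\qquad\chi a\in\cV,\qquad(a\cdot\na\varphi)\cdot b=0.$$
Moreover, $\cV$ is stable under convolution in $y$ with radial kernels, and in particular under $e^{s\Delta}$.}
\end{lem}

\begin{proof}
For $d=1$ this is obvious. For $d=2$ the first three claims follow from \eqref{defV}. The fourth follows from $a\cdot\na\varphi=-r^{-1}a^\theta\varphi^\theta e_r$. Finally, $\cV$ consists exactly of the axisymmetric solenoidal fields that depend only on $y$, and radial convolution preserves both properties.
\end{proof}

Let $(u,p)$ be admissible. We test \eqref{NS} with a smooth compactly supported field $\varphi(t)\in\cV$. The pressure disappears. So do the terms linear in $w$, which have zero average, and the term $(V\cdot\na\varphi)\cdot V$, by Lemma \ref{lemV}. For almost every $t$ we obtain
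\begin{equation}\label{weakV}
\int V\cdot\varphi(t)=\int^t\!\!\!\int V\cdot(\p_t\varphi+\Delta\varphi)+(w\cdot\na\varphi)\cdot w.
\end{equation}

We shall measure the solution cell by cell, with the quantities
$$m_k(t)=\|u(t)\|_{L^2(\mathcal C_k)},\qquad b_k(t)=\|w(t)\|_{L^2(\mathcal C_k)},\qquad a_k(t)=\|\na w(t)\|_{L^2(\mathcal C_k)}.$$
By orthogonality, $b_k\leq m_k$ and $\|V\|_{L^2(\mathcal C_k)}\leq m_k$. The Poincar\'e inequality on $\T$, the Sobolev inequality and interpolation give
\begin{equation}\label{PS}
b_k+\|w\|_{L^6(\mathcal C_k)}\lesssim a_k,\quad\|w\|_{L^3(\mathcal C_k)}\lesssim b_k^{\frac12}a_k^{\frac12},\quad\|w\|_{L^4(\mathcal C_k)}^2\lesssim b_k^{\frac12}a_k^{\frac32}.
\end{equation}
In particular, for every function $f$,
\begin{equation}\label{tri}
\int_{\mathcal C_k}|f||w|^2\lesssim\|f\|_{L^2(\mathcal C_k)}\,a_k^2.
\end{equation}
Translations change $\|\cdot\|_{\ul}$ by at most a fixed factor. Hence
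\begin{equation}\label{heat}
\|e^{s\Delta}f\|_{\ul}+s^{\frac12}\|\na e^{s\Delta}f\|_{\ul}\lesssim\|f\|_{\ul}.
\end{equation}

The next lemma says that the oscillating part of the pressure is almost local.

\begin{lem}\label{lemq}
{\sl Let $(u,p)$ be admissible, and let $F=u\otimes u-V\otimes V$. For almost every $t$ and all $k$,
$$\|q\|_{L^{3/2}(\mathcal C_k)}\lesssim\sum_je^{-c|k-j|}\|F\|_{L^{3/2}(\mathcal C_j)}\lesssim\sum_je^{-c|k-j|}m_ja_j.$$}
\end{lem}

The last lemma is the energy inequality relative to a heat flow in $\cV$.

\begin{lem}\label{lemrel}
{\sl Let $(u,p)$ be admissible, and let $\chi\geq0$ be a smooth symmetric function with compact support. Let $h(t)\in\cV$ be a smooth solution of $\p_th=\Delta h$ near the support of $\chi$, up to the time considered. Then $g=V-h$ satisfies, for almost every $t$,
\begin{equation}\label{rel}
\begin{split}
\int\chi|u-h|^2(t)&+2\int^t\!\!\!\int\chi|\na(u-h)|^2\leq\int^t\!\!\!\int\bigl(|g|^2+|w|^2\bigr)(\p_t\chi+\Delta\chi)\\
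&+\int^t\!\!\!\int\bigl(2g\cdot w+|w|^2+2q\bigr)\,w\cdot\na\chi-2\int^t\!\!\!\int\chi\,(w\cdot\na h)\cdot w.
\end{split}
\end{equation}}
\end{lem}

The proofs of Lemmas \ref{lemq} and \ref{lemrel} are given in the Appendix.

\section{The {\it a priori} estimates of $h$, $g$ and $w$}\label{S4}

Throughout this section, $R\geq R_0$, where $R_0\geq10$ is a large constant depending only on $\Lambda$. The solution $(u,p)$ is admissible on an interval containing $[t_0-16R^2,t_0]$. We assume that for some $M\geq1$,
\begin{equation}\label{hypM}
m_k(t)\leq M\Bigl(1+\frac{|k|}R\Bigr)\quad\text{for all $k$ and almost every } t\in\,]t_0-16R^2,t_0[.
\end{equation}
We denote
\begin{equation}\label{defJ}
\cJ=\int_{t_0-16R^2}^{t_0}\int_\Omega e^{-\frac{|y|}R}|\na w|^2\,dx\,dt.
\end{equation}

Fix a smooth symmetric function $\zeta$ which equals $1$ on $Q_{3R}$ and vanishes outside $Q_{7R/2}$ for $t<t_0$. We choose it so that $0\leq\zeta\leq1$, $|\na\zeta|\lesssim R^{-1}$ and $|\p_t\zeta|+|\na^2\zeta|\lesssim R^{-2}$. For $t\leq t_0$ we define
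\begin{equation}\label{defh}
h(t)=\int_{t_0-16R^2}^te^{(t-s)\Delta}S(s)\,ds,\qquad S=(\p_t\zeta+\Delta\zeta)V-2\sum_{i=1}^d\p_i(V\p_i\zeta).
\end{equation}
If $V$ solved the heat equation, $h$ would be equal to $\zeta V$.

\begin{prop}\label{proph}
{\sl One has $h(t)\in\cV$ and $\|h(t)\|_{\ul}\lesssim M$. The field $h$ solves the heat equation in $Q_{3R}$, and
\begin{equation}\label{esth}
|h|+R|\na h|+R^2|\p_th|\lesssim M\quad\text{on } Q_{2R}.
\end{equation}}
\end{prop}

\begin{proof}
We have $S=(\p_t\zeta-\Delta\zeta)V-2\na\zeta\cdot\na V$. If $d=2$, then $\na\zeta\cdot\na V=\p_r\zeta\,\p_rV$. So in both cases $S(s)\in\cV$, and $h(t)\in\cV$ by Lemma \ref{lemV}. By \eqref{heat} and \eqref{hypM},
$$\|h(t)\|_{\ul}\lesssim\int_0^{16R^2}\Bigl(\frac M{R^2}+\frac M{Rs^{1/2}}\Bigr)ds\lesssim M.$$
In particular, the mean value of $|h|^2$ over $Q_{3R}$ is at most $CM^2$. Since $S=0$ on $Q_{3R}$, the interior estimates for the heat equation give \eqref{esth}.
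\end{proof}

We now prove the precise form of \eqref{idea}.

\begin{prop}\label{propg}
{\sl The field $g=V-h$ satisfies
$$R^{-2}\int_{Q_{2R}}|g|^2\lesssim\frac MR\,\cJ.$$}
\end{prop}

\begin{proof}
Let $f(t)\in\cV$ be smooth and compactly supported in $Q_{2R}$, with $\sup_t\|f(t)\|_{\ul}\lesssim M$. Define
$$\varphi(s)=\int_s^{t_0}e^{(t-s)\Delta}f(t)\,dt.$$
Then $\varphi(s)\in\cV$, $\varphi$ vanishes near $s=t_0$, and $\p_t\varphi+\Delta\varphi=-f$. By \eqref{heat}, for $s\in\,]t_0-16R^2,t_0[$ we have $\|\varphi(s)\|_{\ul}\lesssim R^2M$ and $\|\na\varphi(s)\|_{\ul}\lesssim RM$. Hence
\begin{equation}\label{estphi}
\|\na(\zeta\varphi)(s)\|_{\ul}\lesssim RM.
\end{equation}

We use $\zeta\varphi$ as a test field in \eqref{weakV}. Since
$$(\p_t+\Delta)(\zeta\varphi)=-\zeta f+(\p_t\zeta+\Delta\zeta)\varphi+2\na\zeta\cdot\na\varphi,$$
an integration by parts gives
$$\iint\zeta V\cdot f=\iint S\cdot\varphi+\iint\bigl(w\cdot\na(\zeta\varphi)\bigr)\cdot w.$$
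By \eqref{defh} and Fubini's theorem, $\iint S\cdot\varphi=\iint h\cdot f$. Moreover $\zeta=1$ on the support of $f$. Using \eqref{tri} and \eqref{estphi}, we conclude that
\begin{equation}\label{dual}
\iint g\cdot f=\iint\bigl(w\cdot\na(\zeta\varphi)\bigr)\cdot w\lesssim RM\int_{t_0-16R^2}^{t_0}\sum_{|k|\leq4R}a_k^2\,dt\lesssim RM\cJ.
\end{equation}

By \eqref{hypM} and Proposition \ref{proph}, the field $\mathbf 1_{Q_{2R}}g$ takes its values in $\cV$ and is bounded by $CM$ in $\|\cdot\|_{\ul}$. Restrict it to slightly smaller cylinders, and mollify in $t$ and radially in $y$. This produces fields $f$ as above which converge to $\mathbf 1_{Q_{2R}}g$ in $L^2$. Passing to the limit in \eqref{dual} proves the proposition.
\end{proof}

The next proposition is the main estimate of the paper.

\begin{prop}\label{propkey}
{\sl Under the assumption \eqref{hypM}, one has
\begin{equation}\label{key}
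\esssup_{t_0-R^2<t<t_0}\int_{B_R}|u-h|^2+\int_{Q_R}|\na(u-h)|^2\lesssim\frac MR\,\cJ.
\end{equation}
The same bound holds with $w$ in place of $u-h$.}
\end{prop}

\begin{proof}
We apply Lemma \ref{lemrel} with a symmetric function $\chi$ which equals $1$ on $Q_R$ and vanishes outside $Q_{2R}$ for $t<t_0$. We take $|\na\chi|\lesssim R^{-1}$ and $|\p_t\chi|+|\Delta\chi|\lesssim R^{-2}$. The left-hand side of \eqref{key} is then bounded by a constant times the sum of
$$I_1=R^{-2}\int_{Q_{2R}}\bigl(|g|^2+|w|^2\bigr),\qquad I_2=R^{-1}\int_{Q_{2R}}\bigl(|g|+|w|\bigr)|w|^2,$$
$$I_3=\int_{Q_{2R}}|\na h||w|^2,\qquad I_4=R^{-1}\int_{Q_{2R}}|q||w|.$$

Proposition \ref{propg}, \eqref{PS} and $R^{-2}\leq M/R$ give $I_1\lesssim MR^{-1}\cJ$. On every cell that meets $B_{2R}$, the $L^2$ norms of $g$ and $w$ are at most $CM$. So \eqref{tri} gives $I_2\lesssim MR^{-1}\cJ$. The same bound for $I_3$ follows from \eqref{esth} and \eqref{PS}.

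For $I_4$ we use Lemma \ref{lemq}. If $|k|\leq3R$, then \eqref{hypM} implies $m_j\lesssim M(1+|k-j|)$. Therefore
\begin{align*}
\int_{B_{2R}}|q||w|&\lesssim\sum_{|k|\leq3R}\sum_je^{-c|k-j|}m_ja_ja_k\\
&\lesssim M\sum_{|k|\leq3R}\sum_je^{-\frac c2|k-j|}\bigl(a_j^2+a_k^2\bigr)\lesssim M\sum_je^{-\frac{|j|}R}a_j^2.
\end{align*}
In the last step we took $R_0\geq4/c$, so that $e^{-\frac c4|k-j|}\leq e^3e^{-|j|/R}$. Thus $I_4\lesssim MR^{-1}\cJ$, and \eqref{key} is proved.

The last assertion holds because $u-h=g+w$, and $g$ and $w$ are orthogonal in $L^2(\T)$, as are their gradients.
\end{proof}

\section{The proof of Theorems \ref{thm1} and \ref{thm2}}\label{S5}

\begin{proof}[Proof of Theorem \ref{thm2}]
The solution is smooth and satisfies \eqref{growth}, so it is admissible. Fix $t_0<0$, and put
$$\cD(R)=\int_{Q_R}|\na w|^2.$$
We take $\delta_0\leq1$, and we let $R_1\geq R_0$ be so large that $\delta_0R_1\geq1+A+|t_0|^{1/2}$.

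We first check that $\cD$ grows at most polynomially. Let $R\geq R_1$. For $t_0-16R^2<t<t_0$, \eqref{growth} gives
\begin{equation}\label{gr2}
|u(t,y,z)|\lesssim\delta_0(R+|y|).
\end{equation}
By the first inequality of Lemma \ref{lemq}, $\|q\|_{L^{3/2}(\mathcal C_k)}\lesssim R^2$ for $|k|\leq3R$. Apply \eqref{rel} with $h=0$ and with the function $\chi$ from the proof of Proposition \ref{propkey}. The cylinder $Q_{2R}$ has measure $CR^{d+2}$, so we get $\cD(R)\lesssim R^{d+4}\leq R^6$. Hence
$$\Sigma=\sup_{R\geq R_1}R^{-6}\cD(R)<\infty.$$

By \eqref{gr2}, the assumption \eqref{hypM} holds with $M=C\delta_0R\geq1$. Proposition \ref{propkey} then gives, for every $R\geq R_1$,
$$\cD(R)\lesssim\delta_0\cJ\leq\delta_0\Bigl(\cD(4R)+\sum_{j\geq4}e^{-j}\cD\bigl((j+1)R\bigr)\Bigr)\lesssim\delta_0\Sigma R^6.$$
Thus $\Sigma\leq C\delta_0\Sigma$, where $C$ depends only on $\Lambda$. If $C\delta_0<1$, then $\Sigma=0$. Since $t_0$ is arbitrary and $\bar w=0$, we conclude that $w=0$.

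Now \eqref{weakV} says that $\p_tV-\Delta V$ is orthogonal to all test fields in $\cV$. This field belongs to $\cV$, so it vanishes. The interior estimates for the heat equation and \eqref{gr2} give $|\p_tV|+|\na^2V|\lesssim R^{-1}$ on $Q_R$. Letting $R\to\infty$, we find that $V$ is affine in $y$ and independent of $t$. The affine fields in $\cV$ are those listed in the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
In case (a) we rotate the axes so that both periods lie in the plane $x_1=0$, and we take $d=1$. In case (b) we take $d=2$. We need to make the pressure periodic and, when $d=1$, to remove the flux. Both are achieved by a change of frame.

Since $\na p$ is periodic, there is a smooth function $\lambda(t)\in\R^{3-d}$ such that $p-\lambda(t)\cdot z$ is periodic in $z$. Write $u=(u_y,u_z)$. Averaging the $z$ components of \eqref{NS} over $\T$ gives
$$\p_t\bar u_z+\dive_y\overline{u_z\otimes u_y}-\Delta_y\bar u_z=-\lambda(t).$$
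Integrate this against $R^{-d}\phi(y/R)$, where $\phi\geq0$ is a test function with integral one. Then integrate in time, and let $R\to\infty$. We find that $P(t)=-\int_{-1}^t\lambda(s)\,ds$ satisfies $|P(t)|\leq2\|u\|_{L^\infty}$.

If $d=1$, the condition $\dive u=0$ shows that $\bar u_1$ depends only on $t$, and we choose $X(t)$ with $X'=(\bar u_1,P)$. If $d=2$, we choose $X(t)$ with $X'=(0,0,P)$ and $X$ parallel to $e_3$. Set
$$u^*(t,x)=u(t,x+X(t))-X'(t),\qquad p^*(t,x)=p(t,x+X(t))+X''(t)\cdot x.$$
Then $(u^*,p^*)$ is a smooth solution of \eqref{NS}, and both $u^*$ and $p^*$ are periodic in $z$. Moreover $u^*$ is bounded, and its average belongs to $\cV$. By Theorem \ref{thm2}, $u^*$ is affine, hence constant. So $u$ depends only on $t$. For such a field the Duhamel formula reduces to $u(t)=u(s)$, which proves the last assertion.
\end{proof}

\section{The case of weak solutions in an infinite cylinder}\label{S6}

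In this section $d=1$, and we prove Theorem \ref{thm3}.

\begin{defi}\label{defLE}
{\sl A local energy solution with initial value $u_0$ is a suitable solution $(u,p)$ on $]0,\infty[\times\Omega$ such that $\bar u_1=0$, $u(t)\to u_0$ in $L^2_{\rm loc}$ as $t\to0$, and for every $T<\infty$
$$\esssup_{0<t<T}\|u(t)\|_{\ul}^2+\sup_k\int_0^T\|\na u\|_{L^2(\mathcal C_k)}^2\,dt<\infty.$$}
\end{defi}

Such a solution is admissible. A nonzero constant flux can be removed by a Galilean transformation. We begin with a rough bound, which allows the local energy to grow in time.

\begin{lem}\label{lemrough}
{\sl There is $C_0$ such that for $T\geq1$, $L=C_0M_0^2T^{1/2}$ and all $y_0\in\R$,
\begin{equation}\label{rough}
\esssup_{0<t<2T}\int_{|y-y_0|<L}|u|^2\,dx+\int_0^{2T}\!\!\int_{|y-y_0|<L}|\na u|^2\,dx\,dt\lesssim M_0^2L.
\end{equation}
In particular, $\|u(t)\|_{\ul}\leq C_1M_0^2T^{1/4}$ for almost every $t\in\,]0,2T[$, with $C_1\geq1$.}
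\end{lem}

\begin{proof}
Let
$$\varpi(y)=\exp\Bigl(-\sqrt{1+(y-y_0)^2/L^2}\Bigr),\qquad E(t)=\sup_{y_0}\int\varpi|u(t)|^2.$$
Then $|\varpi'|\leq\varpi/L$, $|\varpi''|\lesssim\varpi/L^2$ and $\varpi(k)\leq e^{|k-j|/L}\varpi(j)$. Also $m(t)=\|u(t)\|_{\ul}$ satisfies $m^2\lesssim E$.

We apply \eqref{rel} with $h=0$ and $\chi=\varpi$, starting from time $0$. This is justified by truncation and dominated convergence, in view of Definition \ref{defLE} and Lemma \ref{lemq}. By \eqref{PS} and Lemma \ref{lemq}, the cubic terms are bounded at each time by
$$\frac{Cm}L\sum_k\varpi(k)\,b_k^{\frac12}a_k^{\frac12}\sum_je^{-c|k-j|}a_j\lesssim\frac mL\Bigl(\int\varpi|w|^2\Bigr)^{\frac14}\Bigl(\int\varpi|\na w|^2\Bigr)^{\frac34}.$$
Here we used the inequalities of H\"older and Young for sequences, and we took $C_0$ so large that $1/L\leq c$. The right-hand side is at most $\int\varpi|\na w|^2+CL^{-4}E^3$. Hence, for almost every $t$,
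$$\int\varpi|u(t)|^2+\int_0^t\!\!\int\varpi|\na u|^2\leq CM_0^2L+C\int_0^t\bigl(L^{-2}E+L^{-4}E^3\bigr)\,ds.$$

The function $E$ is locally bounded. Take the supremum in $y_0$ and compare with the corresponding ordinary differential equation. We find that the right-hand side is at most $2CM_0^2L$ as long as $tM_0^4L^{-2}$ is smaller than a fixed constant. This holds for $t\leq2T$ if $C_0$ is large.
\end{proof}

We shall use the following form of the regularity criterion of Caffarelli, Kohn and Nirenberg \cite{CKN}; see \cite{Lin}, and \cite{NRS} for the higher derivatives. There is $\varepsilon_*>0$ such that a suitable weak solution in $]-1,0[\times\{|x|<1\}$ with
\begin{equation}\label{CKN}
\int_{-1}^0\int_{|x|<1}\bigl(|u|^3+|p|^{\frac32}\bigr)\,dx\,dt\leq\varepsilon_*
\end{equation}
satisfies $|\na^ju|\leq C_j$ in $]-\frac14,0[\times\{|x|<\frac12\}$ for every $j\geq0$. The constants $C_j$ are absolute.

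\begin{lem}\label{lemdecay}
{\sl There is $C_2$ with the following property. Let $T\geq C_2M_0^{10}$ and $1\leq M\leq C_1M_0^2T^{1/4}$. Assume that $\|u(t)\|_{\ul}\leq M$ for almost every $t\in\,]T/4,2T[$. Then $u$ is smooth for $T\leq t<2T$, and for these times
$$\|w(t)\|_{W^{1,\infty}}\lesssim e^{-cT/M^2}.$$}
\end{lem}

\begin{proof}
Let $R=KM$, where $K\geq R_0$ is a large constant to be fixed. The assumptions give
\begin{equation}\label{TM}
\frac T{M^2}\geq C_1^{-2}C_2^{\frac25}\,T^{\frac1{10}}.
\end{equation}
We choose $C_2$ after $K$, and large enough that $R^2\leq T/60$. For $T/2\leq s\leq2T$, let
$$Y(s)=\sup\Bigl\{\int_{t_0-R^2}^{t_0}\int_{|y-y_0|<R}|\na w|^2:\ s\leq t_0\leq2T,\ y_0\in\R\Bigr\}.$$
Since $R\leq T^{1/2}\leq L$, Lemma \ref{lemrough} gives $Y(T/2)\lesssim M_0^4T^{1/2}\leq T$.

The problem is invariant under translations in $y$. So Proposition \ref{propkey} applies to cylinders centered at any $y_0$, with $2M$ in place of $M$. Suppose that $t_0\geq s+15R^2$. Cut the time interval in \eqref{defJ} into $16$ equal pieces, and cut the $y$ axis into intervals of length $R$. This shows that $\cJ\lesssim Y(s)$. Hence, for $K$ large,
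$$Y(s+15R^2)\leq\frac CK\,Y(s)\leq\frac12Y(s).$$
By iteration,
$$Y(3T/4)\lesssim\varepsilon:=Te^{-cT/R^2}.$$

Now let $t_0\in[T,2T]$ and $x_0=(y_0,z_0)\in\Omega$. Let $h$ be the heat flow attached to the cylinder centered at $(t_0,y_0)$. Since $t_0-15R^2\geq3T/4$, the left-hand side of \eqref{key} is at most $C\varepsilon$. In particular
\begin{equation}\label{wsmall}
\|w(t)\|_{\ul}^2\lesssim\varepsilon\quad\text{for almost every } t\in\,]T,2T[.
\end{equation}

Put $\beta=h(t_0,y_0)$ and $\mathcal Q=\,]t_0-1,t_0[\,\times\{|y-y_0|<1\}\times\T$. By \eqref{esth}, $|h-\beta|\lesssim K^{-1}$ on $\mathcal Q$. Together with \eqref{key} and the Sobolev inequality, this yields
$$\|u-\beta\|_{L^3(\mathcal Q)}\lesssim K^{-1}+\varepsilon^{\frac12}.$$
The average of the first component of \eqref{NS} reads $\p_y(\bar p+\overline{w_1^2})=0$. After subtracting a function of time, we therefore have $p=q-\overline{w_1^2}$. Lemma \ref{lemq} and \eqref{PS} then give
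$$\|p\|_{L^{3/2}(\mathcal Q)}\lesssim M\,Y(3T/4)^{\frac12}\lesssim T^{\frac12}\varepsilon^{\frac12}.$$

The vector $\beta$ is parallel to the periodic directions, so the set $\mathcal Q$ is unchanged in the frame moving with velocity $\beta$. We apply the regularity criterion to
$$u(t_0+t,x_0+x+t\beta)-\beta.$$
Condition \eqref{CKN} holds if we first fix $K$ large and then take $C_2$ large, because of \eqref{TM}. It follows that $|\na^ju|\leq C_j$ on $[T,2T[\times\Omega$ for all $j\geq1$.

The velocity itself is bounded, since $\|u\|_{\ul}\leq M$. The formula for $q$ in the Appendix shows that all space derivatives of $p$ are bounded. Differentiating the equation, we see that $u$ is smooth. Finally, interpolation between \eqref{wsmall} and the bounds on the derivatives gives $\|w(t)\|_{W^{1,\infty}}\lesssim\varepsilon^{1/4}$. By \eqref{TM}, the factor $T^{1/4}$ is absorbed by the exponential.
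\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $t_1=C_2M_0^{10}$. For each $T\geq t_1$, Lemma \ref{lemrough} allows us to apply Lemma \ref{lemdecay} with $M=C_1M_0^2T^{1/4}$. In view of \eqref{TM}, $u$ is smooth for $t\geq t_1$, and
\begin{equation}\label{wdecay}
\|w(t)\|_{W^{1,\infty}}\lesssim e^{-ct^{1/10}}\quad\text{for } t\geq t_1.
\end{equation}

By \eqref{weakV}, $\p_tV-\p_y^2V=-\p_y\sigma$, where $\sigma=\overline{w_1(0,w_2,w_3)}$. Hence
$$V(t)=e^{(t-t_1)\Delta}V(t_1)-\int_{t_1}^t\p_ye^{(t-s)\Delta}\sigma(s)\,ds.$$
By \eqref{wdecay}, the $W^{1,\infty}$ norm of the integral is at most
$$C\int_{t_1}^t(t-s)^{-\frac12}e^{-cs^{1/10}}ds\lesssim t^{-\frac12}.$$

For the free part we use Lemma \ref{lemrough} with $T=t_1$, so that $L=CM_0^7$. It shows that the mean value of $|V(t_1)|$ over any interval of length $2L$ is at most $CM_0$. For $s\geq L^2$ the heat kernel varies on a scale at least $L$, and therefore
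$$\|e^{s\Delta}V(t_1)\|_{L^\infty}+s^{\frac12}\|\p_ye^{s\Delta}V(t_1)\|_{L^\infty}\lesssim M_0.$$
Combining these estimates, we obtain $\|u(t)\|_{L^\infty}+t^{1/2}\|\na u(t)\|_{L^\infty}\lesssim M_0$ for $t\geq CM_0^{14}$.

After enlarging this waiting time by a constant factor, we can apply Lemma \ref{lemdecay} again, now with $M=CM_0$. This gives $\|w(t)\|_{L^\infty}\lesssim e^{-ct/M_0^2}$ and ends the proof.
\end{proof}

\appendix

\section{The proof of Lemmas \ref{lemq} and \ref{lemrel}}

\begin{proof}[Proof of Lemma \ref{lemq}]
Let $\xi=(\eta,n)$ be the Fourier variable on $\Omega$, where $n$ runs over the dual lattice. Define $\mathcal RF$ by
$$\widehat{\mathcal RF}(\xi)=-\mathbf 1_{n\neq0}\sum_{i,l=1}^3\frac{\xi_i\xi_l}{|\xi|^2}\,\widehat F_{il}(\xi).$$
By the Mikhlin theorem and transference, $\mathcal R$ is bounded on $L^{3/2}(\Omega)$.

The kernel $K_n$ of $(|n|^2-\Delta_y)^{-1}$ satisfies $|\na^lK_n(y)|\lesssim|n|^le^{-|n||y|}$ for $|y|\geq1$ and $l\leq2$. Summing over $n\neq0$, we see that the kernel of $\mathcal R$ is bounded by $Ce^{-c|y|}$ for $|y|\geq1$. Hence
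$$\|\mathcal R(\mathbf 1_{\mathcal C_j}F)\|_{L^{3/2}(\mathcal C_k)}\lesssim e^{-c|k-j|}\|F\|_{L^{3/2}(\mathcal C_j)}.$$
Since the solution is admissible, the series $q_0=\sum_j\mathcal R(\mathbf 1_{\mathcal C_j}F)$ converges in $L^1_{\rm loc}(I;L^{3/2}_{\rm loc})$. Its sum satisfies the first inequality of the lemma. The second inequality follows from $F=w\otimes u+V\otimes w$, H\"older's inequality and \eqref{PS}.

It remains to show that $q=q_0$. Subtracting from \eqref{NS} its average over $\T$, we get
\begin{equation}\label{eqw}
\p_tw-\Delta w+\dive(F-\bar F)+\na q=0.
\end{equation}
Taking the divergence shows that $\Delta(q-q_0)=0$. For $\phi\in C_c^\infty(I)$, the function $H=\int\phi(t)(q-q_0)\,dt$ is therefore harmonic, and $\bar H=0$. By \eqref{eqw}, $\na H$ is a sum of derivatives of functions whose $L^1(\mathcal C_k)$ norms grow at most polynomially. So each Fourier coefficient of $\na H$ in $z$ with $n\neq0$ is a tempered solution of $(|n|^2-\Delta_y)f=0$, and it vanishes. Thus $H=0$. Since $\phi$ is arbitrary, $q=q_0$.
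\end{proof}

\begin{proof}[Proof of Lemma \ref{lemrel}]
By Lemma \ref{lemV}, $u\cdot\na\chi=w\cdot\na\chi$, and this function has zero average over $\T$. Hence $|V|^2$ and $\bar p$ do not contribute to the flux in \eqref{LEI}, which becomes
\begin{equation}\label{A1}
\begin{split}
\int\chi|u|^2(t)+2\int^t\!\!\!\int\chi|\na u|^2\leq{}&\int^t\!\!\!\int|u|^2(\p_t\chi+\Delta\chi)\\
&+\int^t\!\!\!\int\bigl(2V\cdot w+|w|^2+2q\bigr)\,w\cdot\na\chi.
\end{split}
\end{equation}

Next we take $\varphi=\chi h$ in \eqref{weakV}. Since $\p_th=\Delta h$, we have
$$(\p_t+\Delta)(\chi h)=(\p_t\chi+\Delta\chi)h+2\sum_i\p_i(\chi\,\p_ih).$$
Integrating by parts and using $\bar w=0$, we obtain
\begin{equation}\label{A2}
\begin{split}
\int\chi\,u\cdot h(t)+2\int^t\!\!\!\int\chi\,\na u:\na h={}&\int^t\!\!\!\int u\cdot h\,(\p_t\chi+\Delta\chi)\\
&+\int^t\!\!\!\int(h\cdot w)(w\cdot\na\chi)+\chi\,(w\cdot\na h)\cdot w.
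\end{split}
\end{equation}
Finally, the heat equation gives
\begin{equation}\label{A3}
\int\chi|h|^2(t)+2\int^t\!\!\!\int\chi|\na h|^2=\int^t\!\!\!\int|h|^2(\p_t\chi+\Delta\chi).
\end{equation}
Add \eqref{A1} and \eqref{A3}, and subtract twice \eqref{A2}. Since the average of $|u-h|^2$ over $\T$ equals $|g|^2+\overline{|w|^2}$, this is \eqref{rel}.
\end{proof}

\end{document}
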